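\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Infinitely many homoclinic orbits and Bernoulli shifts for Hamiltonian systems without convexity or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\small {\bf Abstract:} We remove the convexity assumption from S\'er\'e's theorems on homoclinic orbits of time-periodic first order Hamiltonian systems in $\R^{2N}$. Under conditions weaker than the usual Ambrosetti--Rabinowitz and growth conditions, a hyperbolic equilibrium has infinitely many geometrically distinct homoclinic orbits. No symmetry or transversality is assumed, and the nonlinear part of the Hamiltonian may change sign. For smooth Hamiltonians we also prove an alternative: the stable and unstable manifolds share a continuum through the equilibrium, or an iterate of the time-one map has a Bernoulli shift as a factor on a compact invariant set.
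\end{minipage}
\end{center}

\section{Introduction}

This paper deals with the first order Hamiltonian system
\begin{equation}\label{HS}
 \dot z=JH_z(t,z),\qquad z=(x,y)\in\R^N\times\R^N,\qquad J=\begin{pmatrix}0&I\\-I&0\end{pmatrix},
\end{equation}
where $N\ge1$. We call a continuous, 1-periodic, symmetric matrix function $A(t)$ \emph{hyperbolic} if $\dot z=JA(t)z$ has no Floquet multiplier of modulus one. Our standing assumption is
\begin{description}
\item[$(\mathrm{H}_1)$] $H$, $H_z$ and $H_{zz}$ are continuous and 1-periodic in $t$, $H(t,0)=0$, $H_z(t,0)=0$, and $A(t):=H_{zz}(t,0)$ is hyperbolic.
\end{description}
We write
\[
 W(t,z):=H(t,z)-\tfrac12A(t)z\cdot z,\qquad \tilde H:=\tfrac12H_z\cdot z-H=\tfrac12W_z\cdot z-W .
\]

A \emph{homoclinic orbit} is a solution $u\not\equiv0$ of \eqref{HS} with $u(t)\to0$ as $|t|\to\infty$. Two such orbits are \emph{geometrically distinct} if neither is an integer time shift of the other. Homoclinic orbits decay exponentially and are critical points of the action
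\[
 \cA(u):=\int\Big(\tfrac12(y\cdot\dot x-x\cdot\dot y)-H(t,u)\Big)dt,\qquad u=(x,y).
\]
On solutions we have $\cA(u)=\int\tilde H(t,u)\,dt$. The functional $\cA$ is strongly indefinite, and its invariance under integer shifts destroys the Palais--Smale condition.

The variational theory of this problem began with Coti Zelati, Ekeland and S\'er\'e \cite{CES}. They obtained two homoclinic orbits when $W$ is strictly convex in $z$, has power growth and satisfies
\begin{equation}\tag{AR}
 0<\mu W(t,z)\le W_z(t,z)\cdot z\quad\text{for some }\mu>2\text{ and all }z\ne0 .
\end{equation}
In the same convex setting, S\'er\'e proved that there are infinitely many geometrically distinct homoclinic orbits \cite{S1} (see also \cite{Xu}). Under a countability assumption on the set of homoclinic orbits he then obtained multibump solutions, a Bernoulli shift and positive topological entropy \cite{S2}. Convexity enters these papers through the dual action principle, which turns the problem into one of mountain pass type. Second order systems have that geometry from the start, and were treated by Coti Zelati and Rabinowitz \cite{CR}.

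Hofer and Wysocki \cite{HW} and Tanaka \cite{T} showed that convexity is not needed for the existence of \emph{one} homoclinic orbit. Existence is also known for asymptotically quadratic Hamiltonians \cite{SZ} and for some sign-changing $W$ \cite{BBS}. The multiplicity results without convexity use a symmetry of $H$ in its place, most often evenness in $z$, together with an index theory; see \cite{AS,D,DG} and the survey \cite{BS}. On cotangent bundles of compact manifolds, Cieliebak and S\'er\'e \cite{CS1,CS2} obtained infinitely many homoclinic orbits and a shadowing lemma for nonconvex Hamiltonians by means of pseudoholomorphic curves. Their hypotheses do not cover superquadratic systems in $\R^{2N}$. As far as we know, it has remained open whether the conclusions of \cite{S1,S2} hold in the setting of \cite{HW,T}, where $W$ is neither convex nor symmetric.

We show that they do, and under weaker conditions than (AR). For a $C^1$ function $Q(t,z)$ let $\dot Q:=Q_t+Q_z\cdot JH_z$ be its derivative along \eqref{HS}. We assume the following, where all limits are uniform in $t$.
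\begin{description}
\item[$(\mathrm{H}_2)$] There are continuous, 1-periodic, symmetric matrix functions $A_0$, $A_1$ such that $A_1-A_0$ is positive definite, $(1-s)A+sA_0$ is hyperbolic for all $s\in[0,1]$, $A_1$ is not hyperbolic, and
\[
 H(t,z)\ge\tfrac12A_0(t)z\cdot z\ \text{ for all }(t,z),\qquad \liminf_{|z|\to\infty}\frac{H(t,z)-\frac12A_1(t)z\cdot z}{|z|^2}>0 .
\]
\item[$(\mathrm{H}_3)$] There is a $C^1$ function $Q$, 1-periodic in $t$ and vanishing for $z=0$ and for large $|z|$, such that $E:=\tilde H+\dot Q>0$ for $z\neq0$.
\item[$(\mathrm{H}_4)$] For large $|z|$ there is a $C^1$ function $\Theta$, 1-periodic in $t$, such that $\dot\Theta\le\tilde H$, and $|\Theta|\to\infty$ as $|z|\to\infty$.
\end{description}

\begin{remark}\label{examples}\rm
i) Condition (AR) implies $(\mathrm{H}_3)$ with $Q=0$. It also implies $(\mathrm{H}_2)$ with $A_0=A$ and $A_1=A+\lambda I$, where $\lambda>0$ is an eigenvalue of $-J\frac{d}{dt}-A$ on 1-periodic functions. If moreover $|W_z|\le C|z|\,W_z\cdot z$ for large $|z|$, then $(\mathrm{H}_4)$ holds with $\Theta=\eps\log|z|$ and $\eps>0$ small. This includes the usual growth condition $|W_z|\le C|z|^{\mu-1}$. No bound on $W_z$ is needed if $H\in C^1$ and one of the inequalities $\pm H_t\le CH^2$ holds for large $|z|$, since we can then take $\Theta=\pm\eps\log H$.

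ii) Suppose that $\tilde H>0$ for $z\ne0$, $\liminf_{|z|\to\infty}\tilde H>0$ and $|H_z|\le C|z|$. Then $(\mathrm{H}_3)$ and $(\mathrm{H}_4)$ hold with $Q=0$ and $\Theta=\eps\log|z|$. Thus asymptotically quadratic Hamiltonians satisfying $(\mathrm{H}_2)$ are allowed.

iii) Let $W=a(t)|z|^\mu-\lambda U(t,z)$ be as in $(\mathrm{H}_1)$, with $a>0$, $|U_z|\le C|z|^{\kappa-1}$ and $2<\kappa<\mu$. This $W$ may change sign and need not be even. For small $|\lambda|$, $(\mathrm{H}_2)$ holds with $A_0=A-\eps I$, and $(\mathrm{H}_4)$ holds as in i). By hyperbolicity there is a 1-periodic quadratic form $Q_0$ whose derivative along $\dot z=JAz$ is at least $|z|^2$. Let $Q$ be a small multiple of $Q_0$, cut off outside a small ball. For $\lambda=0$ we get $E\ge\eps'(|z|^2+|z|^\mu)$ with $\eps'>0$. The terms containing $\lambda$ are $O(|\lambda||z|^\kappa)$, so $(\mathrm{H}_3)$ holds for small $|\lambda|$.
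\end{remark}

Our first result is the following.

\begin{theorem}\label{thm1}
Assume $(\mathrm{H}_1)$--$(\mathrm{H}_4)$. Then \eqref{HS} possesses infinitely many geometrically distinct homoclinic orbits.
\end{theorem}

The second result concerns the time-one map $\phi$ of \eqref{HS}. For $c>0$ put
\[
 \Lambda^c:=\{0\}\cup\{u(0): u\text{ is a homoclinic orbit with }\cA(u)\le c\}.
\]
This set lies in both the stable and the unstable manifold of $0$, and we shall see that it is compact. We say that $H$ is \emph{smooth in $z$} if all its $z$-derivatives exist and are continuous in $(t,z)$.

\begin{theorem}\label{thm2}
Assume $(\mathrm{H}_1)$--$(\mathrm{H}_4)$. Assume also that $H$ is smooth in $z$, or that the set of actions of homoclinic orbits has empty interior. There is $c_0>0$ such that for each $c>c_0$ at least one of the following holds.
\begin{description}
\item[(a)] The connected component of $0$ in $\Lambda^c$ has more than one point.
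\item[(b)] There are $R>0$ and a nonempty set $\cK$ of homoclinic orbits, compact in the uniform norm, with the following property. For every $\eps>0$ there is $L\in\mathbb N$ such that, for every nonempty $\cP\subset\Z$ whose points are at least $L$ apart, there are a solution $u:\R\to\R^{2N}$ with $|u|\le R$ and orbits $u_\tau\in\cK$, $\tau\in\cP$, satisfying
\begin{equation}\label{shadow}
 |u(t)-u_\tau(t-\tau)|\le\eps\quad\text{whenever $\tau$ is a point of $\cP$ nearest to $t$.}
\end{equation}
If $\cP$ is finite, $u$ can be chosen homoclinic. If $\cP+T=\cP$ with $T\in\mathbb N$, it can be chosen $T$-periodic.

Moreover, there are $L\in\mathbb N$ and a compact set $\Xi=\phi^L(\Xi)$ such that the shift on $\{0,1\}^{\Z}$ is a topological factor of $\phi^L|_\Xi$. In particular, $\phi$ has positive topological entropy on a compact invariant set.
\end{description}
\end{theorem}

Alternative (a) cannot be omitted, since an autonomous system with $N=1$ has zero entropy. If there are only countably many homoclinic orbits, then (b) holds with no extra smoothness. The continuity of $H_{zz}$, which some of the existence results quoted above do not require, is used throughout the proof.

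Without convexity we have no dual functional, and without symmetry no index theory. We work instead with loops of a large period $k$, as in \cite{T}, and reduce their action to finite dimensions by Chaperon's broken trajectories \cite{Ch}. A loop which almost solves \eqref{HS} and has bounded action spends a long time near $0$. If (a) fails, one such time interval can be selected in a locally constant way. We then add an exponentially small term to the action, which cuts the loop on this interval and attaches its two ends to the stable and unstable manifolds. The resulting function $g$ of finitely many variables has a compact critical set and keeps the linking geometry of the periodic problem. Its nontrivial critical points below level $c$ are \emph{exact} homoclinic orbits. Multibump solutions are critical points of sums of weakly coupled copies of $g$.

Several ingredients are classical. The indirect argument for multiplicity goes back to \cite{CR,S1}, the truncation and the linking to Rabinowitz \cite{R}, the boundary value problem near $0$ to Shilnikov \cite{Sh}, and Lemma \ref{deform} is an instance of the Wa\.zewski--Conley principle \cite{Co}. For Schr\"odinger equations, multibump solutions were built from nontrivial local degree or critical groups in \cite{A,ASZ,C}. The paper \cite{C} is the closest of these in aim, as it treats a strongly indefinite equation without symmetry or convexity.

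Section 2 sets up the generating functions and the discrete action. Section 3 contains the cutting lemma and the deformation lemma. The two theorems are proved in Section 4.

\section{Preliminaries}

From now on $(\mathrm{H}_1)$--$(\mathrm{H}_4)$ are in force, and $B_\rho$ denotes the open ball of radius $\rho$ about $0$.

Let $\Phi$ be the fundamental matrix of $\dot z=JA(t)z$ with $\Phi(0)=I$. The stable and unstable subspaces of the symplectic matrix $\Phi(1)$ are complementary and Lagrangian. A linear symplectic change of variables preserves our hypotheses and the action, so we may assume that these subspaces are $\{y=0\}$ and $\{x=0\}$, respectively. Put $\Pi(x,y):=(x,0)$ and
\[
 \mathcal G(t,s):=\Phi(t)\Pi\Phi(s)^{-1}\ \ (s<t),\qquad \mathcal G(t,s):=\Phi(t)(\Pi-I)\Phi(s)^{-1}\ \ (s>t).
\]
There are $K\ge1$ and $\nu>0$ with $|\mathcal G(t,s)|\le Ke^{-2\nu|t-s|}$. Fix $r_1\in(0,1]$ such that $|W_{zz}|\le\nu/(4K)$ for $|z|\le r_1$, and let $r:=r_1/(4K)$.

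\begin{lemma}\label{passage}
Let $\ell\in\mathbb N$ and $\xi,\eta\in\R^N$ with $|\xi|,|\eta|<r$.
\begin{description}
\item[(i)] There is exactly one solution $u^\ell_{\xi,\eta}:[0,\ell]\to\bar B_{r_1}$ of \eqref{HS} with $x(0)=\xi$ and $y(\ell)=\eta$. There are also solutions $u^+_\xi:[0,\infty)\to\bar B_{r_1}$ with $x(0)=\xi$ and $u^-_\eta:(-\infty,0]\to\bar B_{r_1}$ with $y(0)=\eta$. In the uniform norm these solutions are $C^1$ functions of $(\xi,\eta)$, and they are $C^\infty$ if $H$ is smooth in $z$.
\item[(ii)] Any two solutions $u=(x,y)$ and $\bar u=(\bar x,\bar y)$ from $[0,\ell]$ to $\bar B_{r_1}$ satisfy
\begin{equation}\label{est}
 |u(t)-\bar u(t)|\le2K\Big(e^{-\nu t}|x(0)-\bar x(0)|+e^{-\nu(\ell-t)}|y(\ell)-\bar y(\ell)|\Big).
\end{equation}
\end{description}
\end{lemma}

\begin{proof}
The boundary value problem in (i) is equivalent to
\[
 u(t)=\Phi(t)(\xi,0)+\Phi(t-\ell)(0,\eta)+\int_0^\ell\mathcal G(t,s)JW_z(s,u(s))\,ds .
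\]
Let $\omega>0$ be a weight with $\omega(s)\le e^{\nu|t-s|}\omega(t)$. On functions with values in $\bar B_{r_1}$, the integral term has Lipschitz constant at most $K\cdot\frac{\nu}{4K}\cdot\frac2\nu=\frac12$ for the norm $\sup|u|/\omega$. With $\omega=1$ we obtain a unique fixed point, of norm at most $2K(|\xi|+|\eta|)<r_1$. The implicit function theorem gives its regularity. On a half-line we omit the term belonging to the missing endpoint and argue in the same way. For (ii), take for $\omega$ the bracket in \eqref{est}, or $\omega=1$ if the bracket vanishes.
\end{proof}

Take $\bar u=0$ in \eqref{est} and let the length of the interval tend to infinity. We see that $u^+_\xi$ and $u^-_\eta$ decay exponentially, uniformly in $\xi$ and $\eta$. We also see that every homoclinic orbit decays exponentially and leaves $\bar B_{r_1}$.

\begin{definition}
Let $u=(x,y)$ be a $C^1$ family of solutions on $[t_1,t_2]$, parametrized by $\xi=x(t_1)$ and $\eta=y(t_2)$. Its generating function is
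\[
 G(\xi,\eta):=\cA(u)-\tfrac12\,\xi\cdot y(t_1)-\tfrac12\,x(t_2)\cdot\eta .
\]
\end{definition}
The first variation of $\cA$ at a solution is $\frac12[y\cdot\delta x-x\cdot\delta y]_{t_1}^{t_2}$. Hence
\begin{equation}\label{gen}
 \partial_\xi G=-y(t_1),\qquad\partial_\eta G=-x(t_2),\qquad G-\tfrac12\nabla G\cdot(\xi,\eta)=\cA(u).
\end{equation}
If the Hamiltonian depends on a parameter $s$, the same computation gives
\begin{equation}\label{mono}
 \partial_sG=-\int_{t_1}^{t_2}(\partial_sH)(t,u)\,dt .
\end{equation}
Let $G^\ell$ be the generating function of $u^\ell_{\xi,\eta}$. By \eqref{gen} it is of class $C^2$.

\begin{lemma}\label{limit}
On $\{|\xi|,|\eta|<r\}$ the functions $G^\ell$ converge to a $C^2$ function $G^\infty$, and for some $C_0>0$ the differences $\Delta^\ell:=G^\ell-G^\infty$ satisfy
\begin{equation}\label{Delta}
 |\Delta^\ell|+|\nabla\Delta^\ell|\le\eps_\ell:=C_0e^{-\nu\ell}.
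\end{equation}
Moreover,
\begin{equation}\label{Ginf}
 u^+_\xi(0)=(\xi,-\partial_\xi G^\infty),\quad u^-_\eta(0)=(-\partial_\eta G^\infty,\eta),\quad G^\infty-\tfrac12\nabla G^\infty\cdot(\xi,\eta)=\cA(u^+_\xi)+\cA(u^-_\eta).
\end{equation}
In particular, $\partial_\xi G^\infty$ depends only on $\xi$, and $\partial_\eta G^\infty$ only on $\eta$.
\end{lemma}

\begin{proof}
By \eqref{est}, $|u^\ell_{\xi,\eta}(0)-u^+_\xi(0)|$ and $|u^\ell_{\xi,\eta}(\ell)-u^-_\eta(0)|$ are at most $4Kr_1e^{-\nu\ell}$. Together with \eqref{gen} and $G^\ell(0,0)=0$, this gives the convergence, \eqref{Delta} and the first two formulas in \eqref{Ginf}. These formulas show that $G^\infty\in C^2$. Next, $|u^\ell_{\xi,\eta}(t)|\le r_1(e^{-\nu t}+e^{-\nu(\ell-t)})$ and $|\tilde H|\le C|z|^2$ on $\bar B_{r_1}$. Dominated convergence on the two halves of $[0,\ell]$ yields $\cA(u^\ell_{\xi,\eta})\to\cA(u^+_\xi)+\cA(u^-_\eta)$, which is the last formula.
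\end{proof}

We now define the level $c_0$. Put $S:=A_1-A_0$ and $\cL:=-J\frac d{dt}-A_0$. By $(\mathrm{H}_2)$ there are $\sigma,C_1>0$ with
\begin{equation}\label{lower}
 H\ge\tfrac12A_0z\cdot z\qquad\text{and}\qquad H\ge\tfrac12\big(A_0+(1+2\sigma)S\big)z\cdot z-C_1 .
\end{equation}
Since $A_1$ is not hyperbolic, $\cL\zeta_0=S\zeta_0$ has a real almost periodic solution $\zeta_0\not\equiv0$. Let $0\not\equiv\psi\in C_c^\infty(0,1)$ and $\zeta(t):=\psi(t/n_0)\zeta_0(t)$. Then $\cL\zeta=S\zeta+O(1/n_0)$ on $[0,n_0]$, and $\int S\zeta\cdot\zeta\,dt\to\infty$ as $n_0\to\infty$. Both integrals in the next formula equal $\int S\zeta\cdot\zeta\,dt+O(1)$. So we can fix $n_0\in\mathbb N$ such that
\begin{equation}\label{test}
 0<\int S^{-1}\cL\zeta\cdot\cL\zeta\,dt\le(1+\sigma)\int\cL\zeta\cdot\zeta\,dt .
\end{equation}
We set $c_0:=n_0C_1$ and fix $c>c_0$.

Choose $R_0\ge1$ such that $Q=0$ and $(\mathrm{H}_4)$ holds for $|z|\ge R_0$. Then choose $R>R_0$ with
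\begin{equation}\label{R}
 \min_{|z|=R}|\Theta|>\max_{|z|=R_0}|\Theta|+c+1 .
\end{equation}

\begin{lemma}\label{trunc}
There is a Hamiltonian $\hat H$, equal to $H$ for $|z|\le R$, which satisfies $(\mathrm{H}_1)$, \eqref{lower}, and $(\mathrm{H}_3)$ with the same $Q$. For large $|z|$ it has the form $\frac12A_\infty(t)z\cdot z-1$, where $\dot z=JA_\infty z$ has no nonzero solution of integer period. If $H$ is smooth in $z$, so is $\hat H$.
\end{lemma}

\begin{proof}
Let $V:=W/|z|^2$. For $|z|\ge R_0$ we have $z\cdot V_z=2\tilde H/|z|^2>0$, so $V$ is bounded below. Take $s_1\ge\sup_{0<|z|\le R}V$ so large that $A+2s_1I\ge A_0+(1+2\sigma)S$. Given $s_2>s_1$, let $\Gamma$ be smooth and nondecreasing, with $\Gamma(s)=s$ for $s\le s_1$ and $\Gamma(s)=s_2$ for $s\ge s_1+1$. Let $\vartheta$ be smooth, with $\vartheta=0$ on $[0,R]$, $\vartheta'>0$ on $(R,\infty)$ and $\vartheta(\rho)=1-\rho^{-2}$ for large $\rho$. With $C>s_1+1-\inf V$ define
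\[
 \hat H:=\tfrac12Az\cdot z+|z|^2\Big(\Gamma\big(V+C\vartheta(|z|)\big)+\vartheta(|z|)\Big).
\]
Then $\hat H=H$ for $|z|\le R$, and $\hat H\ge\min\{H,\frac12Az\cdot z+s_1|z|^2\}$, which gives \eqref{lower}. For $|z|>R$ we have $\frac12\hat H_z\cdot z-\hat H\ge\frac12|z|^3\vartheta'(|z|)>0$, which gives $(\mathrm{H}_3)$. For large $|z|$, $\hat H$ has the stated form with $A_\infty=A+2(s_2+1)I$. Finally, $-J\frac d{dt}-A$ has only countably many eigenvalues on functions of integer period, and we choose $s_2$ so that $2(s_2+1)$ is not among them.
\end{proof}

\begin{lemma}\label{bound}
Let $u$ be a solution on $[t_1,t_2]$ for $H$ or for $\hat H$, and let $E$ be the corresponding function in $(\mathrm{H}_3)$. If $|u(t_1)|,|u(t_2)|\le R_0$ and $\int_{t_1}^{t_2}E(t,u)\,dt\le c+1$, then $|u|<R$ on $[t_1,t_2]$.
\end{lemma}

\begin{proof}
Otherwise $u$ crosses the shell $R_0\le|z|\le R$ both outwards and inwards. The function $\Theta$ has constant sign on the connected set $\R\times\{|z|=R\}$. By \eqref{R}, it therefore increases by more than $c+1$ along one of the two crossings. This is impossible, because $\dot\Theta\le\tilde H=E$ in the shell and $E\ge0$ everywhere.
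\end{proof}

A homoclinic orbit satisfies $\cA(u)=\int_\R E(t,u)\,dt$. Hence $H$ and $\hat H$ have the same homoclinic orbits of action at most $c$, and these lie in $B_R$. All solutions constructed below will take values in $\bar B_R$. \emph{From now on we replace $H$ by $\hat H$}, and keep the letters $H$, $\tilde H$ and $E$.

Now $H_{zz}$ is bounded, and $E$ has a positive lower bound outside each neighbourhood of $z=0$. By Gronwall's inequality, for each $\rho>0$ there is $e(\rho)>0$ such that every solution on an interval $I$ of length one satisfies
\begin{equation}\label{cost}
 \max_I|u|\ge\rho\quad\Longrightarrow\quad\int_IE(t,u)\,dt\ge e(\rho).
\end{equation}
Thus every homoclinic orbit has action at least $e(r_1)$. Also, a solution with $\int_\R E(t,u)\,dt<\infty$ tends to $0$ as $|t|\to\infty$. Consequently
\begin{equation}\label{Lambda}
 \Lambda^c=\Big\{u(0):u\text{ solves \eqref{HS} on $\R$ and }\int_\R E(t,u)\,dt\le c\Big\}.
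\end{equation}
This subset of $B_R$ is closed by Fatou's lemma, so it is compact.

We turn to the discrete action. Fix $m\in\mathbb N$ such that $m/4$ bounds the norms of $H_{zz}$, $A_0$ and $A_0+(1+2\sigma)S$. For $t\in\frac1m\Z$ and any $\xi,\eta\in\R^N$, the equations
\[
 x(s)=\xi+\int_t^sH_y,\qquad y(s)=\eta+\int_s^{t+1/m}H_x
\]
define a contraction with constant $\frac12$ in the uniform norm. So there is a unique solution on $[t,t+\frac1m]$ with $x(t)=\xi$ and $y(t+\frac1m)=\eta$. Its generating function $G_t$ is $C^2$, and $C^\infty$ if $H$ is smooth in $z$.

For an integer $k\ge n_0$, let $Z$ be the Euclidean space of $k$-periodic sequences $w=(w_t)_{t\in\frac1m\Z}$, with $w_t=(x_t,y_t)\in\R^{2N}$ and $\|w\|^2=\sum_{0\le t<k}|w_t|^2$. Define
\[
 f(w):=\sum_{0\le t<k}\big(x_t\cdot y_t+G_t(x_t,y_{t+1/m})\big).
\]
The \emph{broken orbit} $\gamma_w$ is the $k$-periodic function which on each interval $(t,t+\frac1m)$ is the solution with data $(x_t,y_{t+1/m})$. By \eqref{gen},
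\begin{gather}
 \gamma_w(t+)=w_t-(0,\partial_{x_t}f),\qquad\gamma_w(t-)=w_t-(\partial_{y_t}f,0),\label{jump}\\
 f(w)-\tfrac12\nabla f(w)\cdot w=\int_0^k\tilde H(t,\gamma_w)\,dt.\label{euler}
\end{gather}
In particular, the critical points of $f$ correspond to the $k$-periodic solutions.

The same construction applies to any $k$-periodic Hamiltonian whose Hessian is bounded by $m/4$, even if it jumps at integer times. By \eqref{mono}, a larger Hamiltonian has a smaller discrete action. For a Hamiltonian $\frac12B(t)z\cdot z$ the discrete action is a quadratic form, which we denote by $\fq[B]$. Since $H_z-A_\infty z$ is bounded, the broken orbits of the same $w$ for $H$ and for $\frac12A_\infty z\cdot z$ differ by a bounded amount. So $\nabla f-\nabla\fq[A_\infty]$ is bounded by \eqref{jump}. The form $\fq[A_\infty]$ is nondegenerate, and therefore
\begin{equation}\label{coercive}
 \|\nabla f(w)\|\to\infty\quad\text{as }\|w\|\to\infty .
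\end{equation}
Below, $H_*$ denotes singular homology with coefficients in $\Z_2$.

\begin{lemma}\label{link}
There is $b\in(0,c_0]$, independent of $k$, with the following property. For each $k\ge n_0$ there are a closed topological disc $D\subset Z$, with boundary $\partial D$, and a set $\Sigma\subset Z$ such that
\[
 f\le0\text{ on }\partial D,\qquad f\le c_0\text{ on }D,\qquad f\ge b\text{ on }\Sigma,
\]
and the inclusion induces a nonzero map $H_*(D,\partial D)\to H_*(Z,Z\setminus\Sigma)$.
\end{lemma}

\begin{proof}
The gradient of $\fq[A]$ is a difference operator with 1-periodic coefficients that do not depend on $k$. On complex sequences with $w_{t+1}=e^{i\omega}w_t$ it acts as a Hermitian matrix, which depends continuously on $\omega\in\R/2\pi\Z$. This matrix is invertible, since a vector in its kernel would give the Floquet multiplier $e^{i\omega}$. By the discrete Fourier transform, the eigenvalues of $\fq[A]$ on $Z$ are bounded away from $0$, uniformly in $k$. Let $Z^+$ be the sum of the positive eigenspaces. The form $\fq[A]$ is the second order Taylor polynomial of $f$ at $0$, and there are only $m$ different functions $G_t$. Hence $f-\fq[A]=o(\|w\|^2)$ as $w\to0$, uniformly in $k$. So there are $\rho,b>0$, independent of $k$, with
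\[
 f\ge b\quad\text{on }\Sigma:=\{w\in Z^+:\|w\|=\rho\}.
\]

Let $\chi$ be the indicator function of $[0,n_0]+k\Z$, and put $\fq_s:=\fq[A_0+s\chi S]$ for $0\le s\le1+2\sigma$. These forms are nonincreasing in $s$, and \eqref{lower} gives
\begin{equation}\label{upper}
 f\le\fq_0,\qquad f\le\fq_{1+2\sigma}+c_0 .
\end{equation}
Let $Z^-$ be a maximal subspace on which $\fq_0$ is negative definite. By $(\mathrm{H}_2)$, $\fq_0$ is joined to $\fq[A]$ by a path of nondegenerate forms, so the two have the same index. The first inequality in \eqref{upper} implies $\fq[A]\le\fq_0$. Therefore $Z=Z^-\oplus Z^+$.

On $L^2(\R/k\Z,\R^{2N})$ the operator $\cL$ is self-adjoint and has a compact inverse. Test the compact self-adjoint operator $\chi S^{1/2}\cL^{-1}S^{1/2}\chi$ with the function $S^{-1/2}\cL\zeta$. By \eqref{test} it has an eigenvalue $1/s_0$ with $0<s_0\le1+\sigma$. If $v$ is an eigenfunction, then $u:=\cL^{-1}S^{1/2}\chi v$ is a nonzero $k$-periodic solution of $\cL u=s_0\chi Su$. Its values on $\frac1m\Z$ form a vector $w^0\ne0$ in the kernel of $\fq_{s_0}$. For $0\neq w^-\in Z^-$ and $\lambda\in\R$ we have
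\[
 \fq_{1+2\sigma}(w^-+\lambda w^0)\le\fq_{s_0}(w^-+\lambda w^0)=\fq_{s_0}(w^-)\le\fq_0(w^-)<0 .
\]
In particular $w^0\notin Z^-$. By \eqref{mono}, the derivative of $\fq_s(w^0)$ at $s=s_0$ is $-\frac12\int_0^{n_0}Su\cdot u\,dt<0$, so $\fq_{1+2\sigma}(w^0)<0$ as well. Thus $\fq_{1+2\sigma}$ is negative definite on $Z^-\oplus\R w^0$.

Write $Z^-\oplus\R w^0=Z^-\oplus\R w^1$ with $w^1\in Z^+$ and $\|w^1\|=1$, and let
\[
 D:=\{w^-+\lambda w^1:\ w^-\in Z^-,\ \|w^-\|\le\varrho,\ 0\le\lambda\le\varrho\}.
\]
For large $\varrho>\rho$, \eqref{upper} gives $f\le0$ on $\partial D$ and $f\le c_0$ on $D$. Since $\rho w^1\in D\cap\Sigma$, we have $b\le c_0$. Finally, the map $w^-+w^+\mapsto(w^-,\|w^+\|-\rho)$ sends $(Z,Z\setminus\Sigma)$ to $(Z^-\times\R,(Z^-\times\R)\setminus\{0\})$. It maps $D$ homeomorphically onto a convex neighbourhood of $0$, so its restriction to $(D,\partial D)$ induces an isomorphism in homology. This proves the last assertion.
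\end{proof}

\section{A cutting lemma and a deformation lemma}

Throughout this section we suppose that alternative (a) of Theorem \ref{thm2} fails, that is,
\begin{equation}\label{S}
 \{0\}\text{ is a connected component of }\Lambda^c .
\end{equation}
Fix $r_2\in(0,r)$ so small that every solution with $|u(0)|\le2r_2$ stays in $\bar B_{r_1}$ on $[0,1]$. In a compact metric space, each component is the intersection of the open and closed sets containing it. So \eqref{S} provides a relatively open and closed subset $\Lambda_0$ of $\Lambda^c$ with $0\in\Lambda_0\subset B_{r_2}$. Choose $\theta\in C_c^\infty(B_{r_2},[0,1])$ equal to $1$ near $\Lambda_0$ and to $0$ near $\Lambda^c\setminus\Lambda_0$. Then the open set
\[
 \mathcal O:=\{z\in\R^{2N}:\ \theta\equiv0\text{ near }z\ \text{ or }\ \theta\equiv1\text{ near }z\}
\]
contains $\Lambda^c$. Fix $r_3>0$ with $\theta=1$ on $B_{2r_3}$, and an integer $M>(c+1)/e(r_3)$.

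For large $\ell\in\mathbb N$ we take $k:=M(\ell+1)$, and divide the integers in $[0,k)$ into the blocks $\{a_i,\dots,a_i+\ell\}$, where $a_i:=(i-1)(\ell+1)$ and $1\le i\le M$. For $w\in Z$ put
\[
 \pi_i(w):=\prod_{n=a_i}^{a_i+\ell}\theta(w_n),\qquad\lambda_i:=\pi_i\prod_{j<i}(1-\pi_j),
\]
\[
 X(w):=\sum_{i=1}^M\lambda_i(w)\,x_{a_i},\qquad Y(w):=\sum_{i=1}^M\lambda_i(w)\,y_{a_i+\ell}.
\]
The weights $\lambda_i$ select the first block on which $w$ is close to $0$. The maps $X$ and $Y$ are smooth, and $|X|,|Y|\le r_2$ because $\sum_i\lambda_i\le1$. Their partial derivatives with respect to $w_t$ are bounded independently of $\ell$ and $w$. These derivatives vanish unless $t\in\Z$ and $|w_t|<r_2$.

\begin{lemma}[Cutting Lemma]\label{cut}
The following holds for all large $\ell$. Let $w\in Z$ and $p,q\in\R^N$ satisfy
\begin{equation}\label{almost}
 f(w)\le c+\eps_\ell,\qquad|p|,|q|\le2\eps_\ell,\qquad\nabla f(w)=\nabla(p\cdot X+q\cdot Y)(w).
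\end{equation}
\begin{description}
\item[(i)] In a neighbourhood of $w$, one of the $\lambda_i$ is identically $1$ and the others vanish. Thus $X=x_a$ and $Y=y_{a+\ell}$ there, with $a=a_i$.
\item[(ii)] $\gamma_w(a+t)=u^\ell_{X,Y}(t)$ for $0<t<\ell$, where $X=X(w)$ and $Y=Y(w)$.
\item[(iii)] Let $d:=k-\ell$. The function $v_w(t):=\gamma_w(a+\ell+t)$, $0<t<d$, extends to a solution $v_w:[0,d]\to B_R$ of \eqref{HS} with
\begin{equation}\label{ends}
 v_w(0)=\big(q-\partial_\eta G^\ell(X,Y),\,Y\big),\qquad v_w(d)=\big(X,\,p-\partial_\xi G^\ell(X,Y)\big).
\end{equation}
\end{description}
\end{lemma}

\begin{proof}
Let $\mathcal N:=\{n\in\Z:|w_n|<r_2\}$. By \eqref{jump} and \eqref{almost}, $\gamma_w(t\pm)=w_t$ for $t\notin\mathcal N$, while $|\gamma_w(n\pm)-w_n|\le C\eps_\ell$ for $n\in\mathcal N$. Here and below $C$ does not depend on $\ell$. For the same reason, $|\nabla f(w)\cdot w|\le Ck\eps_\ell$. The integral of $\dot Q(t,\gamma_w)$ over a period is, up to sign, the sum of the jumps of $Q(t,\gamma_w)$, and so it is also $O(k\eps_\ell)$. Hence \eqref{euler} gives
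\begin{equation}\label{energy}
 \int_0^kE(t,\gamma_w)\,dt\le c+Ck\eps_\ell .
\end{equation}
By \eqref{Delta}, $k\eps_\ell\to0$ as $\ell\to\infty$. We take $\ell$ so large that the right-hand side of \eqref{energy} is at most $c+1$, and that $|\gamma_w(n\pm)-w_n|<\min\{r_2,r_3\}$.

If $\theta(w_n)\ne1$, then $|\gamma_w(n+)|\ge r_3$. By \eqref{cost}, the interval $(n,n+1)$ then contributes at least $e(r_3)$ to \eqref{energy}. This happens for fewer than $M$ integers $n\in[0,k)$, so $\pi_i(w)=1$ for some $i$. In particular $\mathcal N\ne\emptyset$. Between two consecutive points of $\mathcal N$, $\gamma_w$ is a solution with endpoints in $B_{2r_2}\subset B_{R_0}$. Lemma \ref{bound} shows that $|\gamma_w|<R$ everywhere.

We claim that, for large $\ell$, $w_n\in\mathcal O$ for every $n\in\Z$. Otherwise there are $\ell_j\to\infty$, sequences $w^j$ satisfying \eqref{almost}, and integers $n_j$ with $w^j_{n_j}\notin\mathcal O$. These points are bounded, so along a subsequence they converge to some $\bar z\notin\mathcal O$. The jumps of $\gamma_{w^j}(n_j+\cdot)$ occur at integers and tend to $0$ uniformly. Therefore these functions converge locally uniformly to the solution $u$ with $u(0)=\bar z$. Since $E\ge0$ and the periods tend to infinity, \eqref{energy} gives $\int_\R E(t,u)\,dt\le c$. Then $\bar z\in\Lambda^c\subset\mathcal O$ by \eqref{Lambda}, a contradiction.

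By the claim, each $\pi_i$ is identically $0$ or identically $1$ near $w$. They do not all vanish, and (i) follows. Now \eqref{almost} says that $\partial_{x_a}f=p$, that $\partial_{y_{a+\ell}}f=q$, and that all other partial derivatives of $f$ vanish at $w$. By \eqref{jump}, $\gamma_w$ is a solution on $(a,a+\ell)$ and on $(a+\ell,a+k)$, and
\[
 \gamma_w(a-)=\gamma_w(a+)+(0,p),\qquad\gamma_w((a+\ell)+)=\gamma_w((a+\ell)-)+(q,0).
\]
For $n=a,\dots,a+\ell-1$ we have $|\gamma_w(n+)|<2r_2$, so $|\gamma_w|\le r_1$ on $(a,a+\ell)$. The boundary data of this arc are $x_a=X$ and $y_{a+\ell}=Y$. Uniqueness in Lemma \ref{passage} gives (ii). Finally, \eqref{ends} follows from the last display and \eqref{gen}.
\end{proof}

Put $\alpha:=\frac12\min\{b,e(r_1)\}$. We now fix $\ell$ so large that Lemma \ref{cut} holds, $k\ge n_0$ and $\eps_\ell<\min\{\alpha,c-c_0\}$. This also fixes $k$, $d$ and $Z$. Define
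\begin{equation}\label{g}
 g(w):=f(w)-\Delta^\ell\big(X(w),Y(w)\big),\qquad w\in Z .
\end{equation}
The function $g$ is $C^2$, and $C^\infty$ if $H$ is smooth in $z$. By \eqref{coercive}, $\|\nabla g(w)\|\to\infty$ as $\|w\|\to\infty$.

\begin{lemma}\label{crit}
\begin{description}
\item[(i)] Let $w$ be a critical point of $g$ with $g(w)\le c$. Then
\[
 u_w(t):=\begin{cases}u^-_{Y(w)}(t),&t\le0,\\ v_w(t),&0\le t\le d,\\ u^+_{X(w)}(t-d),&t\ge d,\end{cases}
\]
is either the zero solution or a homoclinic orbit, and $\cA(u_w)=g(w)$.
\item[(ii)] Under the hypotheses of Theorem \ref{thm2}, there is $\beta\in(\alpha,c)$ such that $\alpha$ and $\beta$ are regular values of $g$ and
\[
 H_*(\{g<\beta\},\{g<\alpha\})\ne0 .
\]
\end{description}
\end{lemma}

\begin{proof}
(i) The point $w$ satisfies \eqref{almost} with $(p,q)=\nabla\Delta^\ell(X,Y)$. By \eqref{ends} and \eqref{Ginf},
\[
 v_w(0)=(-\partial_\eta G^\infty,Y)=u^-_Y(0),\qquad v_w(d)=(X,-\partial_\xi G^\infty)=u^+_X(0).
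\]
So $u_w$ is a solution, and it tends to $0$ at both ends. Near $w$ we have $g=f-G^\ell(x_a,y_{a+\ell})+G^\infty(x_a,y_{a+\ell})$. Hence \eqref{euler}, \eqref{gen}, \eqref{Ginf} and Lemma \ref{cut}(ii) give
\[
 g(w)=g(w)-\tfrac12\nabla g(w)\cdot w=\int_0^k\tilde H(t,\gamma_w)\,dt-\cA(u^\ell_{X,Y})+\cA(u^+_X)+\cA(u^-_Y)=\cA(u_w).
\]

(ii) By (i), every critical value of $g$ in $(0,c]$ is the action of a homoclinic orbit, and so is at least $e(r_1)$. Thus $\alpha$ is a regular value. There is also a regular value $\beta\in(c_0+\eps_\ell,c)$. This follows from Sard's theorem if $H$ is smooth in $z$, and from (i) if the set of actions has empty interior. Since $|g-f|\le\eps_\ell<\alpha\le b/2$, Lemma \ref{link} gives
\[
 (D,\partial D)\subset(\{g<\beta\},\{g<\alpha\})\subset(Z,Z\setminus\Sigma).
\]
The composite inclusion is nonzero in homology, so the middle pair has nonzero homology.
\end{proof}

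With $\beta$ as in Lemma \ref{crit}(ii), the number
\[
 \delta:=\tfrac12\inf\big\{\|\nabla g(w)\|:\ g(w)\in\{\alpha,\beta\}\big\}
\]
is positive. The next lemma uses this same $\delta$ for every number $n$ of factors, which is what will give positive entropy.

\begin{lemma}[Deformation Lemma]\label{deform}
Let $n\in\mathbb N$, and let $\Psi\in C^2(Z^n)$ be bounded with $\|\nabla_{w^i}\Psi\|\le\delta$ for $i=1,\dots,n$. Then
\[
 F(w^1,\dots,w^n):=\sum_{i=1}^ng(w^i)+\Psi(w^1,\dots,w^n)
\]
has a critical point with $\alpha\le g(w^i)\le\beta$ for all $i$.
\end{lemma}

\begin{proof}
Let $\mathcal U:=\{g<\beta\}^n$, and let $\mathcal V$ be the set of points of $\mathcal U$ with $g(w^i)<\alpha$ for at least one $i$. Then $(\mathcal U,\mathcal V)$ is the $n$-th power of the open pair $(\{g<\beta\},\{g<\alpha\})$. By the K\"unneth formula and Lemma \ref{crit}(ii), $H_*(\mathcal U,\mathcal V)\ne0$.

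Consider the flow of the bounded, locally Lipschitz vector field $-\nabla F/(1+\|\nabla F\|)$. If $g(w^i)\in\{\alpha,\beta\}$, then
\[
 \nabla g(w^i)\cdot\nabla_{w^i}F\ge\|\nabla g(w^i)\|\big(\|\nabla g(w^i)\|-\delta\big)>0 ,
\]
so $g(w^i)$ is strictly decreasing along the flow at such a point. Hence $\mathcal U$ and $\mathcal V$ are positively invariant.

Suppose that $F$ has no critical point in the closed set $\mathcal M:=\{\alpha\le g\le\beta\}^n$. Since $\|\nabla F\|\to\infty$ at infinity, $\|\nabla F\|$ has a positive lower bound on $\mathcal M$. The function $F$ is bounded on $\mathcal M$, so there is $T>0$ such that no flow line stays in $\mathcal M$ during $[0,T]$. As $\mathcal U\setminus\mathcal V\subset\mathcal M$, the time-$T$ map sends $\mathcal U$ into $\mathcal V$. It is homotopic to the identity through maps of the pair $(\mathcal U,\mathcal V)$. Therefore $H_*(\mathcal U,\mathcal V)=0$, a contradiction.
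\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that (a) fails, so that Section 3 applies. Let
\[
 \mathcal C:=\{w\in Z:\ \nabla g(w)=0,\ \alpha\le g(w)\le\beta\},\qquad\cK:=\{u_w:w\in\mathcal C\}.
\]
The set $\mathcal C$ is compact, and it is nonempty by Lemma \ref{deform} with $n=1$ and $\Psi=0$. By Lemma \ref{crit}(i), $\cK$ consists of homoclinic orbits with actions in $[\alpha,\beta]$. By Lemmas \ref{passage}(i) and \ref{cut}(i), the map $w\mapsto u_w$ is continuous on $\mathcal C$ for the uniform norm. So $\cK$ is compact. Let $\eps>0$ be given; we may assume $\eps\le r_1/4$.

\emph{Step 1: gluing.} Let $\tau_1<\dots<\tau_n<\tau_{n+1}$ satisfy $\tau_{i+1}-\tau_i\ge L$, where $\tau_1,\dots,\tau_n\in\Z$ and $\tau_{n+1}\in\Z\cup\{\infty\}$. If $\tau_{n+1}=\infty$, we let $\cP=\{\tau_1,\dots,\tau_n\}$. Otherwise we let $\cP=\{\tau_1,\dots,\tau_n\}+T\Z$ with $T=\tau_{n+1}-\tau_1$. Put $\ell_i:=\tau_{i+1}-\tau_i-d$ and $\Delta^\infty:=0$. Reading the indices of $w^i$ and $\ell_i$ modulo $n$, define
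\[
 \Psi(w^1,\dots,w^n):=\sum_{i=1}^n\Delta^{\ell_i}\big(X(w^i),Y(w^{i+1})\big).
\]
Each $w^i$ occurs in at most two terms. So \eqref{Delta} gives $\|\nabla_{w^i}\Psi\|\le C\eps_{L-d}$, with $C$ independent of $n$, $L$ and the $\tau_i$. Take $L\ge\max\{k,2d\}$ with $C\eps_{L-d}\le\delta$. Then $\ell_i\ge\ell$ for all $i$. Let $(w^1,\dots,w^n)$ be the critical point given by Lemma \ref{deform}, and write $X_i=X(w^i)$ and $Y_i=Y(w^i)$. Then $w^i$ satisfies \eqref{almost} with
\begin{align*}
 p&=\partial_\xi\Delta^\ell(X_i,Y_i)-\partial_\xi\Delta^{\ell_i}(X_i,Y_{i+1}),\\
 q&=\partial_\eta\Delta^\ell(X_i,Y_i)-\partial_\eta\Delta^{\ell_{i-1}}(X_{i-1},Y_i).
\end{align*}
By the last assertion of Lemma \ref{limit}, the terms containing $G^\infty$ cancel in both differences. Hence \eqref{ends} becomes
\[
 v_{w^i}(d)=\big(X_i,-\partial_\xi G^{\ell_i}(X_i,Y_{i+1})\big),\qquad v_{w^{i+1}}(0)=\big(-\partial_\eta G^{\ell_i}(X_i,Y_{i+1}),Y_{i+1}\big).
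\]
If $\ell_i<\infty$, these are the initial and the final point of $u^{\ell_i}_{X_i,Y_{i+1}}$, by \eqref{gen}. If $\ell_n=\infty$, then for $i=n$ they are $u^+_{X_n}(0)$ and $u^-_{Y_1}(0)$, by \eqref{Ginf}. Define
\[
 u(t):=\begin{cases}v_{w^i}(t-\tau_i),&\tau_i\le t\le\tau_i+d,\\ u^{\ell_i}_{X_i,Y_{i+1}}(t-\tau_i-d),&\tau_i+d\le t\le\tau_{i+1}<\infty .\end{cases}
\]
If $\tau_{n+1}<\infty$, extend $u$ with period $T$. Otherwise extend it by $u^-_{Y_1}(t-\tau_1)$ for $t\le\tau_1$ and by $u^+_{X_n}(t-\tau_n-d)$ for $t\ge\tau_n+d$; then $u(t)\to0$ as $|t|\to\infty$. In both cases $u$ is a solution with values in $B_R$, and hence a solution of the original system.

\emph{Step 2: shadowing.} We have $\|\nabla g(w^i)\|\le C\eps_{L-d}$ and $\alpha\le g(w^i)\le\beta$, and $\|\nabla g\|\to\infty$ at infinity. So there are $\bar w^i\in\mathcal C$ with $\|w^i-\bar w^i\|\le\omega(L)$, where $\omega(L)\to0$ as $L\to\infty$, independently of $n$ and the $\tau_i$. By Lemma \ref{cut}(i) and the compactness of $\mathcal C$, the points $w^i$ and $\bar w^i$ select the same block when $L$ is large. Hence $|v_{w^i}-v_{\bar w^i}|\le C\omega(L)$ on $[0,d]$. On the two intervals adjacent to $[\tau_i,\tau_i+d]$, we compare $u$ with the tails of $u_{\bar w^i}$ by means of \eqref{est}. For all $t$ whose nearest point in $\cP$ is $\tau_i$, this gives
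\[
 |u(t)-u_{\bar w^i}(t-\tau_i)|\le C\omega(L)+4Kr_1e^{-\nu(L/2-d)} .
\]
For large $L$ the right-hand side is at most $\eps$, which proves \eqref{shadow} for finite and for periodic $\cP$. Since the orbits in $\cK$ leave $\bar B_{r_1}$, we also have $u\not\equiv0$. For a general $\cP$, apply the result to $\cP\cap[-j,j]$ and let $j\to\infty$. The Arzel\`a--Ascoli theorem, the compactness of $\cK$ and a diagonal argument give a solution satisfying \eqref{shadow} and $|u|\le R$.

\emph{Step 3: the Bernoulli shift.} Each orbit in $\cK$ lies in $\bar B_{r_1}$ outside $[0,d]$, so it leaves this ball during $[0,d]$. Take $\eps=r_1/4$, and increase $L$ so that all orbits in $\cK$ have modulus at most $r_1/4$ for $|t|\ge L/2$. For a solution $u$ and $j\in\Z$ let $m_j(u):=\max_{[jL,jL+d]}|u|$. If $\cP\subset L\Z$, the solution obtained above satisfies
\begin{equation}\label{code}
 m_j(u)\ge\tfrac34r_1\ \text{ if }jL\in\cP,\qquad m_j(u)\le\tfrac12r_1\ \text{ if }jL\notin\cP .
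\end{equation}
For $\cP=\emptyset$ the same is true of $u=0$. Let $\Xi$ be the set of values $u(0)$ of all solutions $u:\R\to\bar B_R$ such that $m_j(u)\notin(\frac12r_1,\frac34r_1)$ for every $j$. Then $\Xi$ is compact and $\phi^L(\Xi)=\Xi$. Assign to $u(0)\in\Xi$ the sequence in $\{0,1\}^{\Z}$ whose $j$-th entry is $1$ exactly when $m_j(u)\ge\frac34r_1$. This map is continuous and intertwines $\phi^L$ with the shift. It is onto by \eqref{code}. Hence the topological entropy of $\phi$ on $\bigcup_{0\le i<L}\phi^i(\Xi)$ is at least $(\log2)/L$, and (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that the original system \eqref{HS} has only finitely many geometrically distinct homoclinic orbits. Then the set of their actions is finite. Each $\Lambda^c$ is countable, and hence totally disconnected. So Theorem \ref{thm2} applies and its alternative (a) fails.

For a homoclinic orbit $u$, let $\mathfrak n(u)$ be the number of $j\in\Z$ with $\max_{[j,j+d]}|u|\ge\frac34r_1$. This number is finite and invariant under integer shifts, so by our assumption it takes only finitely many values. On the other hand, the homoclinic orbit associated with $\cP=\{L,2L,\dots,nL\}$ satisfies $\mathfrak n(u)\ge n$ by \eqref{code}. Since $n$ is arbitrary, this is a contradiction.
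\end{proof}

\end{document}
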